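# Stokes waves of any depth: a single branch, infinitely many energy extrema, and instability of all steep waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Stokes waves of any given depth, finite or infinite, form a single analytic curve. This removes every hypothesis from a recent theorem of Aghayev, Byrnes and Pelinovsky on the zero eigenvalue of the co-periodic stability problem. We then bound the number of real unstable eigenvalues from below by the winding of the speed–momentum curve, and determine that winding up to a bounded error. It follows that energy and speed have infinitely many extrema, and that every sufficiently steep wave is spectrally unstable. The number of unstable modes and the largest growth rate both tend to infinity.

## 1. Introduction

We consider two-dimensional irrotational gravity waves with $g=1$, period $2\pi$ and mean depth $d\in(0,\infty]$. A *Stokes wave* is a smooth travelling wave with speed $c>0$ and periodic velocity potential, whose profile $\eta$ is even, nonconstant, of mean zero, and nonincreasing on $[0,\pi]$.

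Let $\psi$ be the surface potential, $H$ the energy and $P=\int\eta\psi_x\,dx$ the momentum. Let $q_c<q_t$ be the fluid speeds at crest and trough in the frame of the wave. Following Tanaka [T] and Longuet-Higgins and Fox [LF], put
$$\omega=1-q_c/q_t,\qquad \varepsilon=q_c/\sqrt{2\tanh d}.$$

*Eigenvalues* are those of the Euler equations linearized in the frame of the wave, for $2\pi$-periodic perturbations. For $\lambda\ge0$, let $N(\lambda)$ be the number of real eigenvalues in $(\lambda,\infty)$, counted with geometric multiplicity.

### Previously known results

**The zero eigenvalue.** Tanaka [T] found numerically that stability changes at an extremum of the energy. Formal explanations are in [S, ZS]. Dyachenko and Pelinovsky [DP] proved a local version in deep water under nondegeneracy assumptions.

In finite depth, the main theorem of Aghayev, Byrnes and Pelinovsky [ABP] says that zero has geometric multiplicity 2, and algebraic multiplicity 4 if and only if $dP/dc\ne0$. It uses $c$ as a parameter and assumes three nondegeneracy conditions, two of which fail numerically at points of the branch. It does not show that a critical point of the energy, or an unstable eigenvalue, exists.

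**The branch.** The Morse index is unbounded near the highest wave; see Plotnikov [P2], Buffoni, Dancer and Toland [BDT], and Kozlov [Kz]. Shargorodsky [Sh] gave upper and lower bounds of different orders in deep water. These results do not distinguish turning points from secondary bifurcations. Kobayashi [Ko] gave computer-assisted uniqueness proofs in deep water, for a bounded range of Nekrasov's parameter and for the highest wave.

**Steep waves.** The formal asymptotics of [LF] predict that $c$ and $H$ oscillate with phase $\mu\log\varepsilon$, where
$$\mu=3\kappa\approx2.143,\qquad \kappa\tanh(\pi\kappa/2)=1/\sqrt3 .$$
Computations show growth rates of order $1/q_c$ [LT]. The December 2026 account [BDDS] reports only asymptotic and numerical evidence for both phenomena. Lin [L] proved that certain large solitary waves are unstable, assuming that there are no secondary bifurcations. He also announced a periodic analogue, which I have not seen.

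### New results

All three theorems hold for every $d\in(0,\infty]$.

**Theorem A.** *For each $\omega\in(0,1)$ there is exactly one Stokes wave, and it depends analytically on $\omega$. At every Stokes wave, the symmetric $2\pi$-periodic solutions of the linearized steady problem, with $d$ fixed and $c$ and the Bernoulli constant free, form a one-dimensional space.*

Write a dot for $d/d\omega$. Stokes waves are critical points of $H-cP$ at fixed mass, so $\dot H=c\dot P$.

**Theorem B.**

1. *The algebraic multiplicity of the zero eigenvalue is $4$ if $\dot H\neq0$. It is even and at least $6$ if $\dot H=0$.*
2. *The number $\dot c-i\dot P$ never vanishes. Let $\chi(\omega)$ be its continuous argument, with $-\pi<\chi<0$ for small $\omega$. Then*
$$N(0)\ \ge\ \lceil\chi/\pi\rceil\ \ge\ 0 .$$
*In particular, near any critical point of the energy, the waves with $dH/dc<0$ are unstable.*

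**Theorem C.** *There is an absolute constant $C$ such that every Stokes wave satisfies $C^{-1}\le\varepsilon/(1-\omega)\le C$ and:*

1. $\mu\log(1/\varepsilon)-C\le\chi\le\mu\log(1/\varepsilon)+C\coth d$;
2. $N(\lambda)\ge\dfrac\mu\pi\log\dfrac1{q_c\lambda}-C$ *for $\lambda\ge\sqrt{\coth d}$, while $N(C/q_c)=0$.*

Thus $\chi\to\infty$ as $\omega\to1$. At the points where $\chi$ first exceeds $0,\pi/2,\pi,\dots$, the branch passes through a local maximum of $H$, a maximum of $c$, a minimum of $H$, a minimum of $c$, and so on forever. This proves that the energy and speed extrema recur infinitely often, as conjectured in [LF, ABP].

Moreover, every wave with $\varepsilon$ below an absolute constant is unstable. It has at least $(\mu/\pi)\log(1/\varepsilon)-C$ growing modes, and its largest real eigenvalue is comparable to $1/q_c$.

I do not prove equality in Theorem B(2), nonlinear instability, or the part of the conjecture in [ABP] about their auxiliary parameter $\gamma$.

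**Tools and conventions.** Besides standard elliptic and spectral theory, I use four classical facts:

- Smooth steady waves are real-analytic [Le].
- The Dirichlet–Neumann operator depends analytically on $\eta$ in Sobolev spaces [La].
- The linearized equations have the form recalled in Section 3 [La].
- Near the flat state with $c^2=\tanh d$, the nontrivial symmetric solutions form one analytic curve $\eta=a\cos x+O(a^2)$ [CR].

Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute, except in expansions about a fixed state or at $v=-\infty$.

## 2. Conformal variables

Let $z=x+iy$ map the strip $\{\zeta=u+iv:-h<v<0\}$ conformally onto the fluid, with $z(\zeta+2\pi)=z(\zeta)+2\pi$ and the crest at $z(0)$. Here $h=\infty$ if $d=\infty$. The relative complex potential is $-c\zeta$. Define
$$c/z_\zeta=qe^{i\theta}=U+iV,\qquad r=c/q^2,\qquad\Sigma=q^3/c .$$
Let $R=[0,\pi]\times[-h,0]$, with sides called top, bottom, left and right. Primes denote $u$-derivatives on $v=0$. Unmarked integrals and $\langle\cdot,\cdot\rangle$ are over one period in $u$.

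On the top we have $x'=rU$, $y'=-rV$ and Bernoulli's law $q^2/2+y=b$. These give Nekrasov's equation
$$\Sigma'=3\sin\theta,\qquad\theta_v=(\log q)'=\sin\theta/\Sigma .\tag{1}$$
The angle $\theta$ lies in $[0,\pi/2)$ on the top and vanishes on the other sides. By Hopf's lemma, $\theta>0$ on the open top, and $q$ increases strictly along both top and bottom. The maximum principle gives $q\le q_t$.

Let $G$ and $K$ be the Fourier multipliers $n\tanh nh$ and $n\coth nh$. They and their inverses are set to zero on constants. Then $\langle w,Gw\rangle=\langle w',K^{-1}w'\rangle$ and
$$Ky=x'-1,\qquad Y:=\langle y,Ky\rangle=-\int y>0,\qquad P=cY,\qquad h=d-\frac Y{2\pi}.$$
Plotnikov's potential and operator [P2] are $Q=\cos\theta/\Sigma-\theta'$ and $L=K-Q$. By (1),
$$U'=QV,\qquad V'=r-QU.\tag{2}$$

**Lemma 1.** *We have $Q>0$. Moreover:*

- *(a) On odd functions, $L\ge0$ with kernel $\mathbb RV$.*
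- *(b) For even $e$, $\langle e,Ge\rangle\le\int e'^2/Q$, with equality exactly on $\operatorname{span}\{1,U\}$.*
- *(c) If $\phi\in H^1(R)$ vanishes on the left, right and bottom, then $\int_R|\nabla\phi|^2\ge\int_0^\pi Q\phi^2$, with equality only on $\mathbb RV$.*

*Proof.* The pressure $p=b-y-q^2/2$ is superharmonic and vanishes on the top. It has $p_v<0$ on the bottom, or tends to $+\infty$ if $h=\infty$. Hopf's lemma gives $q^2Q=-p_v>0$ on the top.

On odd functions, $K^{-1}$ is an integral operator on $(0,\pi)$. By the maximum principle its kernel satisfies
$$0<\mathcal K(u,s)\le\frac1\pi\log\Big|\frac{u+s}{u-s}\Big|.\tag{3}$$
Since $KV=V_v=U'=QV$, the operator $Q^{1/2}K^{-1}Q^{1/2}$ has the positive eigenfunction $Q^{1/2}V$ with eigenvalue 1. By the Perron–Frobenius theorem, this eigenvalue is the largest and is simple. This gives (a) and (b). Dirichlet's principle then gives (c). ∎

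Put $\ell=\min(h,1)$ and $\nu=\Sigma(0)$.

**Lemma 2.** *We have $\nu<\ell$, and $\Sigma\ge u/5$ on $[0,\ell]$. On $[0,\pi]$,*
$$\Sigma\asymp\nu+\min(u,\ell),\qquad|\partial_u^j\theta|\le C_j\Sigma^{-j},\qquad Q\lesssim1/\Sigma .$$
*Also $c^2\asymp\ell\asymp\tanh d$ and $\nu/\ell\asymp\varepsilon^3\asymp(1-\omega)^3$.*

*Proof.* Testing (1) with $\sin u$ gives
$$\coth h\int\theta\sin u=\int\frac{\sin\theta\,\sin u}{\Sigma},\tag{4}$$
so $\nu<\tanh h\le\ell$.

For $s\le\ell$, apply Green's identity on $(0,s)\times(-s,0)$ to $\theta\ge0$ and $\sin(\pi u/s)\sinh(\pi(v+s)/s)$. It gives
$$\int_0^s\theta_v\sin\frac{\pi u}s\,du\le\frac{\pi\coth\pi}s\int_0^s\theta\sin\frac{\pi u}s\,du .$$
Here $\theta_v\ge2\theta/(\pi\Sigma(s))$, so $\Sigma(s)\ge2s\tanh\pi/\pi^2>s/5$.

Since $\Sigma\le\nu+3u$, the estimate of $\Sigma$ follows once we show $\Sigma(\pi)\lesssim h$ for $h<1$. Take a cutoff $0\le\xi\le1$ equal to 0 on $[0,h/2]$ and to 1 on $[h,\pi]$, with $|\xi''|\lesssim h^{-2}$. Apply Green's identity to $\theta$ and $\xi(u)(v+h)$. As $\theta_u\le0$ on the right side,
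$$\int_0^\pi\xi\theta\le h\int_0^\pi\xi\theta_v+Ch.$$
By (1), $\Sigma(\pi)/h\le C+\log(10\Sigma(\pi)/h)$, which bounds $\Sigma(\pi)/h$.

Now rescale about a surface point $u_0$ by a small fixed multiple of $\Sigma(u_0)$. We get a bounded harmonic function on a unit half-disc satisfying (1) with $\Sigma\asymp1$. Bounded Neumann data give a Hölder bound, and Schauder estimates then bound all derivatives. This proves the estimates for $\theta$ and $Q$.

On the top, $|z_\zeta|=c^{2/3}\Sigma^{-1/3}$ has mean at least 1, so $c^2\gtrsim\ell$. On the bottom, or at infinity, $c/q$ has mean 1. So $c\le q_t$, that is, $c^2\le\Sigma(\pi)\lesssim\ell$. Hence $q_t^2\asymp\ell$. In finite depth, $d-h$ is positive and at most the wave height, which is at most $q_t^2/2\lesssim\ell$. Thus $\ell\asymp\tanh d$. The last claim follows from $\nu=q_c^3/c$. ∎

The next lemma adapts the classical flow-force bound for solitary waves [KP].

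**Lemma 3.** *If $d<\infty$, then $\eta(0)<d$.*

*Proof.* Bars denote means in $u$ on the top. Put $A=\eta(0)$, $D=d+A$, $\Delta=d-h=-\bar y$ and $I=\overline{y^2x'}$. Let $\Lambda$ be the periodic harmonic function $\operatorname{Im}\int c^2d\zeta/z_\zeta$ that vanishes on the bottom. On the top, $\Lambda_v=2(b-y)x'$ and $\Lambda'=(y^2-2by)'$. Green's identity, first with $y+d$ and then with $v+h$, gives
$$\Lambda|_{v=0}=y^2-2by+2bd-3I,\qquad4b\Delta=3I-\overline{y^2}\le3I .$$

Since $|\nabla\Lambda||\nabla y|=c^2$,
$$2bd-2I=\overline{\Lambda x'}=\frac1{2\pi}\iint\nabla\Lambda\cdot\nabla y\le c^2h.$$
On the left side, Cauchy–Schwarz gives $\Lambda(0)=c^2\int dv/y_v\ge c^2h^2/D$. Therefore
$$A^2-2bA+2bd-3I\ \ge\ \frac hD(2bd-2I)\ \ge\ \frac{2bd^2}D-\frac{7d}{2D}I .$$
If $A\ge d$, then $7d/(2D)<3$, and this yields $A^2(1-2b/D)>0$. So $D>2b>2A$, contradicting $A\ge d$. ∎

## 3. The linearized problem

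With $w=\delta\psi-V\delta\eta$, the linearized equations are
$$\delta\eta_t=(U\delta\eta)_x+G(\eta)w,\qquad w_t=Uw_x-(1-UV_x)\delta\eta .$$
Here $U,V$ are surface values, and $G(\eta)=(x')^{-1}G$ is the Dirichlet–Neumann operator. Put $f=U\delta\eta$ and $X=(f,w)$. By (2), the equations become $X_t=\mathcal AX$, where
$$\mathcal A(f,w)=r^{-1}(f'+Gw,\ w'-Qf)$$
acts on $L^2\times L^2$ with domain $H^1\times H^1$. Up to compact terms, $r(\mathcal A-\lambda)$ is triangular with diagonal entries $\partial_u$. So it is Fredholm of index zero.

**Lemma 4.** *No real $\lambda\ge C/q_c$ is an eigenvalue. This remains true with $G$ replaced by $\tau G$, $0\le\tau\le1$. In particular, $\mathcal A$ has compact resolvent.*

*Proof.* Put $\sigma=\lambda r$. Then $\sigma\Sigma=\lambda q$ and $|\sigma'|\le2\sigma/\Sigma$. By Lemma 2, $\sigma^2+\sigma'>Q^2$ if $C$ is large.

An eigenvector satisfies $(\sigma-\partial_u)f=\tau Gw$ and $(\sigma-\partial_u)w=-Qf$. Since $\|(\sigma-\partial_u)\phi\|^2=\|\phi'\|^2+\int(\sigma^2+\sigma')\phi^2$, we get
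$$\int(\sigma^2+\sigma')f^2\le\|Gw\|^2\le\|w'\|^2\le\int Q^2f^2 .$$
Hence $f=0$, and then $w=0$. ∎

The operator $\mathcal A$ interchanges the spaces
$$\mathcal X_+=\{f\text{ even},\ w\text{ odd}\},\qquad\mathcal X_-=\{f\text{ odd},\ w\text{ even}\}.$$
The equation $\mathcal AX=0$ implies $Lf=0$. By Lemma 1(a), its solutions in $\mathcal X_-$ form the space $Z$ spanned by $Z_1=(0,1)$ and $Z_2=(V,U)$.

The operator $\mathcal A$ is skew for the symplectic form $\Omega(X,\tilde X)=\int r(f\tilde w-w\tilde f)$. The variations of mass and momentum are
$$\delta M=\Omega(X,Z_1)=\int rf,\qquad\delta P=c\,\delta M-\Omega(X,Z_2).$$

The solution space in Theorem A is
$$\mathcal T=\{X\in\mathcal X_+:\ \delta M=0,\ \mathcal AX=\delta c\,Z_2-\delta b\,Z_1\text{ for some }\delta c,\delta b\in\mathbb R\}.$$
Eliminating $w=-G^{-1}(f'+\delta c\,y')$ identifies $\mathcal T$ with the even functions $f$ such that
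$$Lf=\delta c-\delta b\,r,\qquad\int rf=0.\tag{5}$$
For these, $\delta P=\int(yw'-x'f)=Y\delta c-\int f$.

The map $\mathcal A:\mathcal X_+\to\mathcal X_-$ has index zero. With two free parameters and one constraint, the linearized steady problem therefore has index one. So $\dim\mathcal T\ge1$, and the linearized steady map is onto if $\dim\mathcal T=1$.

## 4. Proof of Theorem A

The key step is a nodal-domain argument for a harmonic extension, in the spirit of Courant's theorem and of [FL].

**Proposition 5.** *If $X\in\mathcal T$ and the corresponding variation $\delta\omega$ vanishes, then $X=0$.*

*Proof.* Suppose $X\ne0$. By hypothesis, $\delta q_c/q_c=\delta q_t/q_t$. Call this number $-s/2$. Replacing $X$ by $-X$ if necessary, assume $s\ge0$.

Extend $f$ harmonically so that it equals its mean on the bottom, or is bounded if $h=\infty$. Define the harmonic functions
$$F=f-\delta c\,v-\delta b\,U+s\big(xV+(y-b)U-\tfrac32cv\big),\qquad\tilde F=F-\pi sV .$$
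The bracket comes from the scaling symmetry. By (2), the boundary operator $\partial_v-Q$ sends $V$ to $0$, $U$ to $-r$, and $xV+(y-b)U$ to $3c/2$. With (5), this gives
$$F_v=QF,\qquad\tilde F_v=Q\tilde F\qquad\text{on the top.}$$

These functions have the following properties.

- $F$ is even about $u=0$, and $\tilde F$ is even about $u=\pi$.
- $\tilde F\le F$ in $R$.
- At the corners $O=(0,0)$ and $\tilde O=(\pi,0)$, both equal $-q^2(\delta q+sq/2)=0$, by Bernoulli's law.
- Neither vanishes identically. Otherwise parity gives $s=0$, so $\delta\eta=\delta b$. Then $\delta M=0$ and (5) give $X=0$.

If $h<\infty$, then on the bottom
$$F=\tilde F=\text{const}+\beta q,\qquad\beta=-\delta b-s(b+d).\tag{6}$$
If $h=\infty$, both functions are $a_1v+a_2+O(|v|e^v)$, with the same $a_1,a_2$. If $(a_1,a_2)\ne0$, cut $R$ at a depth where both have one and the same strict sign, and call the cut the bottom. Otherwise both decay exponentially and there is no bottom.

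A *nodal domain* of $F$ is a component of $\{F\ne0\}$ in the closed set $R$. We repeatedly use that two paths in $R$ must meet if their endpoints alternate along $\partial R$.

*Step 1. A nodal domain $D$ of $F$ that misses the right side and the bottom meets both the top and the left side.*

Testing with $F1_D$ gives $\int_D|\nabla F|^2=\int_{D\cap\mathrm{top}}QF^2$. If $D$ missed the top, $F$ would be constant, hence zero. If $D$ missed the left side, Lemma 1(c) and analytic continuation would make $F$ a nonzero multiple of the odd function $V$. Both are impossible.

*Step 2. For each sign there is a path from $O$ to the right side or the bottom, along which $F$ has that strict sign except at $O$.*

The function $F$ is analytic across the top near $O$. The boundary condition and evenness force its leading Taylor term to be a multiple of $\operatorname{Re}\zeta^n$, with $n\ge2$ even. So there are nodal domains $D_1,D_2$ of opposite signs, each containing a small sector with vertex $O$.

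Suppose one of them misses the right side and the bottom. By Step 1 it contains a path from the top to the left side. The other domain cannot cross this path, so it also misses the right side and the bottom.

Thus each $D_j$ meets the left side, and meets the top at some point $T_j$. Say $T_1$ lies between $O$ and $T_2$. A path in $D_1$ from $T_1$ to the left side must then meet a path in $D_2$ from $O$ to $T_2$. This is a contradiction.

Steps 1 and 2 also hold for $\tilde F$ and $\tilde O$, with left and right interchanged.

*Step 3. The depth is finite and $\beta>0$.*

Take paths as in Step 2: a path $\Gamma$ from $O$ on which $F<0$, and a path from $\tilde O$ on which $\tilde F>0$. They are disjoint, because $\tilde F\le F$. The first ends on the right side or the bottom, and the second on the left side or the bottom.

To avoid crossing, both must end on the bottom, the first to the left of the second. This is impossible if $h=\infty$. If $h<\infty$, it gives $\beta>0$ by (6), since $q$ increases along the bottom.

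*Step 4. On the top, $\tilde F\le0$.*

Take a path from $\tilde O$, as in Step 2, on which $\tilde F<0$. If it ends on the left side, it meets $\Gamma$. If it ends on the bottom, then by (6) it can be joined to $\Gamma$ along the bottom within $\{\tilde F<0\}$.

In either case, $O$ and $\tilde O$ are joined through $\{\tilde F<0\}$. A positive nodal domain of $\tilde F$ meeting the top would therefore miss the other three sides. This contradicts Step 1.

*Step 5. Conclusion.* On the top,
$$\tilde F/U=\delta\eta-\delta b+s\big((\pi-x)\eta_x+\eta-b\big).$$
Average over $0<x<\pi$. Since $\eta$ and $\delta\eta$ have mean zero, Step 4 gives
$$0\ge-\delta b-s(\eta(0)+b)=\beta+s(d-\eta(0)).$$
This contradicts Step 3 and Lemma 3. ∎

*Proof of Theorem A.* Proposition 5 gives $\dim\mathcal T=1$. By the implicit function theorem, the symmetric steady solutions near a Stokes wave form an analytic curve with coordinate $\omega$.

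These nearby solutions are Stokes waves, because $\theta>0$ on $(0,\pi)$ and $\theta'(0),\theta'(\pi)\ne0$. Indeed, if $\theta'(0)=0$, then by (1) the leading Taylor term of $\theta$ at $O$ is a multiple of $\operatorname{Re}\zeta^n$ with $n\ge2$. This changes sign in $R$, which is impossible. The same argument applies at $\tilde O$.

Now consider a sequence of Stokes waves of depth $d$ with $\omega$ bounded away from 1. Lemma 2 bounds $c^{\pm1}$, $q^{\pm1}$ and all derivatives of $\theta$. Since $U$ increases along the top, $\cos\theta\ge q_c/q_t$. The depth under the trough is at least $hc/q_t$. So a subsequence converges smoothly, either to a Stokes wave or, if $\omega\to0$, to a flat state. Hence $\omega$ is a proper local homeomorphism from the set of Stokes waves to $(0,1)$, and so a finite covering.

In the flat limit $\Sigma\to c^2$, and (4) forces $c^2=\tanh d$. So the Stokes waves with small $\omega$ are exactly those on the local curve with $a>0$. There $\omega=2a\coth d+O(a^2)$, so the covering has degree one. ∎

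## 5. Proof of Theorem B

### 5.1 The zero eigenvalue

Let $\mathcal N$ be the generalized kernel of $\mathcal A$. Its spectral complement is the range of a power of $\mathcal A$, and is $\Omega$-orthogonal to $\mathcal N$. So $\Omega$ is nondegenerate on $\mathcal N$, and $\dim\mathcal N$ is even.

The subspace $\mathcal N_0=\{X\in\mathcal N:\delta M=\delta P=0\}$ has codimension 2, is invariant, and contains $Z$. Thus
$$\dim\mathcal N=4+\dim(\mathcal N_0/Z).$$
By nilpotency, the quotient is nonzero exactly when some $X\notin Z$ has $\mathcal AX\in Z$ and $\delta M=\delta P=0$. The $\mathcal X_-$ component of such an $X$ lies in $Z$. Its $\mathcal X_+$ component is a nonzero element of $\mathcal T$ with $\delta P=0$. By Theorem A, such an element exists exactly when $\dot P=0$. This proves part 1.

*Remark.* In [ABP] a function of time is subtracted from the potential, so that the variation of $\int\psi\,dx$ has time derivative $-\delta M$. This changes $\mathcal A$ by a rank-one operator that has range $\mathbb RZ_1$ and kills $Z_1$. Algebraic multiplicities are unchanged. The kernel becomes
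$$\{\mathcal AX\in\mathbb RZ_1,\ \delta M=0\}=Z\oplus\{X\in\mathcal T:\delta c=0\}.$$
In that normalization the geometric multiplicity is therefore 2 if $\dot c\ne0$, and 3 if $\dot c=0$.

### 5.2 The winding number is a Morse index

Let $n_+$ denote the positive index of a quadratic form. On even $f\in H^{1/2}$ with $\int rf=0$, define
$$E[f]=-\langle Lf,f\rangle+\frac1Y\Big(\int f\Big)^2,\qquad m=n_+(E)-1 .$$

**Lemma 6.** *We have $(\dot c,\dot P)\ne(0,0)$ and $m=\lceil\chi/\pi\rceil\ge0$.*

*Proof.* Take $f=y-\int ry/\int r$. We have $r\,du=dx/U$, and both $y$ and $1/U$ decrease on $(0,\pi)$. Chebyshev's inequality gives $\int ry\ge0$. So $\int f\le-Y$ and $E[f]\ge\int Qf^2>0$. Hence $m\ge0$.

At small amplitude $a$, we have $\dot P>0$, and $Y$ is of exact order $a^2$. Also $r=r_0+ar_1\cos u+O(a^2)$ and $Q\to\coth d<2\coth2d$. If $f$ is orthogonal to both $r$ and $\cos u$, then $\int f=O(a^2)\|f\|$. So $E$ is negative definite on such $f$, and $m=0$ for small $a$.

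By (5), the identity
$$E(f,\phi)=-\frac pY\int\phi\quad\text{for all }\phi\tag{7}$$
holds exactly when $f\in\mathcal T$ and $\delta P=p$. So where $\dot P\ne0$, the form $E$ is nondegenerate and $m$ is locally constant.

Let $f_\omega\in\mathcal T$ be the tangent to the branch, and suppose $\dot P(\omega_0)=0$. At $\omega_0$ the kernel of $E$ is $\mathbb Rf_{\omega_0}$, and $\int f_{\omega_0}=Y\dot c$. If $\dot c$ also vanished, the Fredholm alternative would solve (7) with $p=1$. That contradicts $\dim\mathcal T=1$.

So $\dot c(\omega_0)\ne0$. For $\omega$ near $\omega_0$, the form $E$ is then nondegenerate, with constant index, on $\{\int\phi=0\}$. By (7), $f_\omega$ spans the $E$-orthogonal complement of this hyperplane, and $E[f_\omega]$ has the sign of $-\dot P\dot c$. Hence $m(\omega)-m(\omega_0)$ equals 1 if $\dot P\dot c<0$, and 0 otherwise. The function $\lceil\chi/\pi\rceil$ obeys the same rule and has the same initial value. ∎

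### 5.3 Counting real eigenvalues

We compare the Morse indices of the two parity classes, an idea due to Jones and Grillakis [J, G]. Here the energy is strongly indefinite, so we use a relative index.

Fix $\lambda>0$ and put $\sigma=\lambda r$. Let
$$\mathcal E=\Big\{e\in H^1\text{ even}:\int re=0\Big\},\qquad\mathcal F=\{f\in L^2\text{ even}\}.$$
Given $(e,f)\in\mathcal E\times\mathcal F$, define a number $\alpha$ and an odd periodic function $o$ by
$$\alpha=-\int Qf\Big/\int r,\qquad o'=Qf+\alpha r+\sigma e .$$
Then $(e,f)\mapsto w=e+\alpha/\lambda+o$ is an isomorphism onto $H^1$. The odd and even parts of $w'-\sigma w$ are $e'-\sigma o$ and $Qf$. Set
$$\mathfrak b_\lambda[e,f]=\int\frac{(e'-\sigma o)^2}Q-\langle e,Ge\rangle+\langle o,Go\rangle-\int Qf^2 .$$

The eigenvalue equation is equivalent to
$$(\partial_u-\sigma)Q^{-1}(\partial_u-\sigma)w+Gw=0.$$
Testing it with $-\tilde w(-u)$ gives the bilinear form of $\mathfrak b_\lambda$. So the nullity of $\mathfrak b_\lambda$ is the geometric multiplicity of $\lambda$.

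Let $\mathfrak b$ be any compact perturbation of $\int e'^2/Q-\int Qf^2$, such as $\mathfrak b_\lambda$. Choose a closed subspace $S\subset\mathcal E$ of finite codimension on which $\mathfrak b$ is coercive. Let $S^\perp$ be its $\mathfrak b$-orthogonal complement in $\mathcal E\times\mathcal F$, and define
$$\operatorname{ind}\mathfrak b=n_+(\mathfrak b|_{S^\perp})-\operatorname{codim}_{\mathcal E}S .$$
On $S^\perp$ the form is a compact perturbation of a uniformly negative form, so the index is finite. Shrinking $S$ increases both terms equally, so the index does not depend on $S$. Ordinary Morse index theory on $S^\perp$ gives two properties.

- **(I1)** If $\mathfrak b$ is positive definite on $S\oplus W$, then $\operatorname{ind}\mathfrak b\ge\dim W-\operatorname{codim}_{\mathcal E}S$.
- **(I2)** For $\tilde{\mathfrak b}$ close to $\mathfrak b$ in norm, $0\le\operatorname{ind}\tilde{\mathfrak b}-\operatorname{ind}\mathfrak b\le\operatorname{nullity}\mathfrak b$.

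**Lemma 7.** *For every $\lambda>0$, $N(\lambda)\ge\operatorname{ind}\mathfrak b_\lambda$.*

*Proof.* For large $\lambda$, Lemma 4 and (I2) let us deform $G$ to $0$ without changing the index. The resulting form has index zero, because $\partial_u-\sigma:H^1\to L^2$ is invertible and so $(e'-\sigma o,f)$ are coordinates.

By (I2), the index does not decrease when $\lambda$ is moved slightly. Afterwards it changes only at eigenvalues, each time by at most the geometric multiplicity. ∎

**Lemma 8.** *For small $\lambda>0$, $\operatorname{ind}\mathfrak b_\lambda\ge m$.*

*Proof.* Write $\mathcal E=\mathbb Re_0\oplus\mathcal E_1$, where $e_0=U-\text{const}$ and $\mathcal E_1$ is closed. Substitute $e=\beta e_0/\lambda+e_1$, which does not change the index. By Lemma 1(b) and (2), as $\lambda\to0$ the form converges in norm to
$$\Big(\int e_1'^2/Q-\langle e_1,Ge_1\rangle\Big)+\mathfrak c,\qquad\mathfrak c=2\beta\langle y',o\rangle+\langle o,Go\rangle-\int Qf^2 .$$
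Here $o'=k+\beta x'$, where $k=Qf+\tilde\alpha r$ has mean $-\beta$. The first summand is coercive on $\mathcal E_1$, so the limit has index $n_+(\mathfrak c)-1$. By (I2), it suffices to show $n_+(\mathfrak c)=n_+(E)$.

Use $(\tilde\alpha,f)$ as coordinates. Let $K_*$ equal $K$ on nonconstant modes and $-2\pi/Y$ on constants. Since $(o+\beta G^{-1}y')'=k+\beta$, completing the square gives
$$\mathfrak c=\langle k,K_*^{-1}k\rangle-\int Qf^2.$$
Introduce an even function $\phi\in H^{1/2}$ as a further variable, and consider the form
$$-\langle K_*\phi,\phi\rangle+2\langle\phi,Qf+\tilde\alpha r\rangle-\int Qf^2 .$$
Completing the square in $\phi$ shows that its positive index is $1+n_+(\mathfrak c)$. Completing the square in $f$ instead leaves $\langle(Q-K_*)\phi,\phi\rangle+2\tilde\alpha\int r\phi$, whose positive index is $1+n_+(E)$. ∎

Lemmas 6–8 prove part 2 of Theorem B.

## 6. Proof of Theorem C

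### 6.1 A uniform form of the Stokes corner

The next lemma is a quantitative version, for smooth waves, of the corner theorem of Amick, Fraenkel and Toland [AFT] and Plotnikov [P1]. As in [AFT], we use the scale-invariant part of Nekrasov's kernel.

**Lemma 9.** *There is an absolute $\delta>0$ such that*
$$W:=|uQ-1/\sqrt3|\lesssim(\nu/u)^\delta+(u/\ell)^\delta\qquad(\nu\le u\le\ell).$$

*Proof.* Put $t=\log u$ and
$$\Theta=\frac{6\theta}\pi,\qquad S=2\sin\theta,\qquad M=\frac{2\Sigma}{3u},\qquad J=\frac SM=3u\theta_v=(\log\Sigma)_t .$$
Then $M_t=S-M$, and $0\le J\le15$ for $u\le\ell$.

The harmonic function
$$\frac1\pi\int_0^\ell\log\Big|\frac{\zeta+s}{\zeta-s}\Big|\,\theta_v(s,0)\,ds$$
is uniformly bounded, is odd in $u$, and has the same Neumann data as $\theta$ on $(-\ell,\ell)$. By reflection, it differs from $\theta$ by $O(|\zeta|/\ell)$ in $|\zeta|<\ell$. Hence
$$\Theta=k*(J1_{t<\log\ell})+O(u/\ell),\qquad k(t)=\frac2{\pi^2}\log\coth\frac{|t|}2.\tag{8}$$
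The kernel $k$ is a probability density with tails $O(e^{-|t|})$.

For $e^4\nu\le u\le\ell$, Lemma 2 gives $\int_{t-4}^tJ\ge4-\log20>1$. So $\Theta\ge k(4)-O(u/\ell)$. For a large absolute $A$, all four functions therefore lie in a fixed compact subset of $(0,\infty)$ on
$$I=[\log(A\nu),\log(\ell/A)].$$
Outside $I$, or if $I$ has length less than 1, the lemma follows from $uQ\lesssim1$.

Let $\Phi(s)=s-1-\log s$. A direct computation gives
$$\Phi(S)=\Phi(J)+\Phi(M)+\Phi(M)_t .\tag{9}$$
The function $S=2\sin(\pi\Theta/6)$ is increasing and strictly concave on $(0,3]$. So $S$ lies strictly between $\Theta$ and 1 unless $\Theta=1$. Also $\Phi(S)/\Phi(\Theta)\to\pi^2/12<1$ as $\Theta\to1$. By compactness,
$$\Phi(S)\le\gamma\Phi(\Theta)\ \text{ on }I,\quad\text{for an absolute }\gamma<1.\tag{10}$$

Let $D(t)=\operatorname{dist}(t,\mathbb R\setminus I)$. Choose $0<a\le1/2$ so small that $k_a=\int_{\mathbb R}ke^{a|t|}dt<1/\gamma$. On $I$, replacing the convolved function in (8) by 1 outside $I$ leaves a total error $O(e^{-D})$. Jensen's inequality then gives
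$$\int_Ie^{aD}\Phi(\Theta)\le k_a\int_Ie^{aD}\Phi(J)+C .$$
From (9), (10) and an integration by parts,
$$\int_Ie^{aD}\big(\Phi(J)+\tfrac12\Phi(M)\big)\le\gamma\int_Ie^{aD}\Phi(\Theta)+C .$$
Together these bound $\int_Ie^{aD}\big((\Theta-1)^2+(M-1)^2\big)$ by an absolute constant.

By Lemma 2, $\Theta_t$, $\Theta_{tt}$ and $M_t$ are bounded. Interpolation on unit intervals gives $|\Theta-1|+|\Theta_t|+|M-1|\lesssim e^{-\delta D}$. The lemma follows because $uQ=2\cos\theta/(3M)-\theta_t$. ∎

### 6.2 The winding number

From now on, integrals in $u$ and inner products are over $(0,\pi)$. We use the following standard consequence of the Prüfer transformation.

**(P)** On an interval of length $T$, with Dirichlet or free ends, the form $\int(\phi_t^2-\kappa^2\phi^2+W_1\phi^2)\,dt$ has $\kappa T/\pi+O(1+\|W_1\|_{L^1})$ negative directions.

Use coordinates $t=\log|\zeta|$ and the angle $\vartheta\in[0,\pi/2]$ from the downward vertical. Put
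$$g(\vartheta)=\frac{\cosh\kappa\vartheta}{\cosh(\kappa\pi/2)},\qquad a_0=\int_0^{\pi/2}g^2\,d\vartheta.$$
Then $g$ is the ground state, with eigenvalue $-\kappa^2$, of the form $\int_0^{\pi/2}F_\vartheta^2\,d\vartheta-F(\pi/2)^2/\sqrt3$. The next eigenvalue is at least 1, by comparison with a Dirichlet condition at $\pi/2$.

*Lower bound.* Let $\nu\le\rho\le\ell$, $\phi\in H^1_0(\log\nu,\log\rho)$ and $f(u)=\phi(\log|u|)$. The Dirichlet integral of the extension $\phi(t)g(\vartheta)$ is at least $\langle Kf,f\rangle$. Hence
$$\langle Lf,f\rangle\le\int\big(a_0(\phi_t^2-\kappa^2\phi^2)+W\phi^2\big)\,dt.\tag{11}$$
By Lemma 9, $\int W\,dt\lesssim1$. Taking $\rho=\ell$ and using (P) gives $m\ge(\kappa/\pi)\log(\ell/\nu)-C$.

*Upper bound.* If $\int f=0$, then $-E[f]=\int_R|\nabla f|^2-\int Qf^2$, where $f$ is extended harmonically as in Section 4. We bound the negative index by Neumann bracketing with these disjoint pieces:

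- the quarter-disc $|\zeta|<A\nu$;
- the sector $A\nu<|\zeta|<\ell/A$;
- $O(1/\ell)$ squares, of side comparable to $\ell$, under $[\ell/A,\pi]$.

Here $A$ is a large absolute constant. If $A\nu\ge\ell/A$, use only squares under $[0,\pi]$. The rest of $R$ contributes a nonnegative term. The quarter-disc and each square contribute $O(1)$ negative directions, by scaling, the bound $Q\lesssim1/\Sigma$ and compactness of the trace.

On the sector write $f=\phi(t)g+F$, with $F(t,\cdot)\perp g$. For an absolute $c_1>0$, the form there is at least
$$\int\big(a_0(\phi_t^2-\kappa^2\phi^2)-2W\phi^2\big)dt+\int(c_1-2W)F(t,\pi/2)^2dt .$$
For large $A$ the last term is nonnegative, by Lemma 9. So (P) gives $m\le(\kappa/\pi)\log(\ell/\nu)+C/\ell$.

With Lemmas 2 and 6, these two bounds prove part 1.

### 6.3 The growth rates

Lemma 4 gives $N(C/q_c)=0$. For the lower bound put $\rho=1/(c\lambda^3)$, so that
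$$\sigma=\rho^{-1/3}\Sigma^{-2/3},\qquad\rho/\nu=(q_c\lambda)^{-3}.$$
The condition $\lambda\ge\sqrt{\coth d}$ gives $\rho\lesssim\ell$, and the claim is trivial if $\rho<\nu$. By monotonicity of $N$ and Lemma 7, it suffices to prove
$$\operatorname{ind}\mathfrak b_\lambda\ge\frac\kappa\pi\log\frac\rho\nu-C\qquad\text{for }\nu\le\rho\le\ell/A_*,\tag{12}$$
where $A_*$ is a large absolute constant, chosen last.

By Lemmas 2 and 9, there is a weight $p$ on $[0,\pi]$ with
$$p\le1/Q,\qquad p\asymp\Sigma,\qquad|p'|\lesssim1,\qquad p=5u/3\ \text{ on }[u_1,u_2]:=[A\nu,\ell/A],$$
for a large absolute $A$. To construct it, note that $5/3<\sqrt3$ and use a cutoff to interpolate between $5u/3$ and a small multiple of $\Sigma$.

*Step 1: decoupling $e$ and $f$.* Take $f$ as in (11), with $\int Qf=0$. Then $\alpha=0$ and $o=o_f+\int_0^u\sigma e$, where $o_f=\int_0^uQf$ is supported in $[\nu,\rho]$.

Since $o(0)=o(\pi)=0$, integration by parts gives
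$$\int p(e'-\sigma o)^2=\int p(e'^2+2\sigma^2e^2+\sigma^2o^2)+2\int(p\sigma)'eo+2\int p\sigma Qef .$$
Also $\langle o,Go\rangle\ge2\langle f,o'\rangle-\langle Kf,f\rangle$ and $|(p\sigma)'|\lesssim\sigma$. Therefore
$$\mathfrak b_\lambda\ge\int p(e'^2+2\sigma^2e^2+\sigma^2o^2)-\langle e,Ge\rangle-\langle Lf,f\rangle-C\int\sigma(e^2+o^2+f^2).$$

We have $p\sigma\asymp(\Sigma/\rho)^{1/3}$. So for a large absolute $B$, and $A_*\ge B$, the first integral absorbs the errors in $e$ and $o$ on $u\ge B\rho$.

On $[0,B\rho]$ we have $\int\sigma\lesssim1$, and hence $\int\sigma o^2\lesssim\int\sigma(e^2+o_f^2)$ there. Moreover $\sigma\,du\lesssim(u/\rho)^{1/3}dt$ and $|o_f|\lesssim\int_t^{\log\rho}|\phi|$. Young's convolution inequality gives
$$\int\sigma(f^2+o_f^2)\lesssim\int(u/\rho)^{1/3}\phi^2\,dt.$$
With $\|e\|_*^2=\int p(e'^2+\sigma^2e^2)$, we obtain
$$\mathfrak b_\lambda\ge\Big\{\|e\|_*^2-\langle e,Ge\rangle-C\int_0^{B\rho}\sigma e^2\Big\}+\Big\{-\langle Lf,f\rangle-C\int(u/\rho)^{1/3}\phi^2dt\Big\}.$$

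By (11) and (P), the second brace is positive definite on a space of such $f$ of dimension at least $(\kappa/\pi)\log(\rho/\nu)-C$. By (I1), it remains to show that the first brace is coercive on a subspace of $\mathcal E$ of bounded codimension.

*Step 2: the first brace.* Fix a small absolute $\tau>0$. On functions with $e(1)=0$, the embedding from the norm $(\int_0^1ue'^2)^{1/2}$ into $L^2((0,1),u^{-2/3}du)$ is Hilbert–Schmidt, because $\int_0^1u^{-2/3}\log(1/u)\,du<\infty$. By scaling,
$$C\int_0^{B\rho}\sigma e^2\le\tau\|e\|_*^2$$
on a closed subspace of bounded codimension.

To estimate $\langle e,Ge\rangle=\langle e',K^{-1}e'\rangle$, split $e'=k_1+k_2+k_3$ over the intervals $[0,u_1]$, $[u_1,u_2]$ and $[u_2,\pi]$.

- By (3), the kernel $\mathcal K$ has Hilbert–Schmidt norm $O(\nu)$ on $[0,u_1]$, where $p\asymp\nu$. So $\langle k_1,K^{-1}k_1\rangle\le\tau\|e\|_*^2$ on a closed subspace of bounded codimension.

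- By (3), $\int_0^\pi\mathcal K(u,s)\,ds/s\le\pi/2$. Schur's test gives
$$\langle k_2,K^{-1}k_2\rangle\le\frac\pi2\int uk_2^2\le\frac{3\pi}{10}\|e\|_*^2.$$

- On $[u_2,\pi]$ we have $p\asymp\ell$ and $\sigma\asymp\Lambda/\ell$, where $\Lambda=(\ell/\rho)^{1/3}$. On this interval, $\|e'\|^2\lesssim\|e\|_*^2/\ell$ and $\|e\|^2\lesssim\ell\|e\|_*^2/\Lambda^2$. Hence $e(u_2)^2\lesssim\|e\|_*^2/\Lambda$. With $e_3(u)=e(\max(u,u_2))$,
$$\langle k_3,K^{-1}k_3\rangle=\langle e_3,Ge_3\rangle\le\|e_3\|\,\|e_3'\|\lesssim\Lambda^{-1/2}\|e\|_*^2 .$$
This is at most $\tau\|e\|_*^2$ once $A_*$ is large.

On a closed subspace of bounded codimension, the first brace is therefore at least
$$\Big(1-\tau-\big(\sqrt{3\pi/10}+2\sqrt\tau\big)^2\Big)\|e\|_*^2 .$$
Since $3\pi<10$, this is coercive for small $\tau$. This proves (12) and completes the proof of Theorem C. ∎
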